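# Multiplicity at most two for SL(3), and Ramakrishnan's density conjecture for GL(3)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over any number field, we show that the absolute values of the Hecke eigenvalues determine a cuspidal representation of GL(3) up to twisting and duality. This determines the fibres of the adjoint lifting. It implies that every cuspidal representation of SL(3) has multiplicity at most two, which is optimal. We also prove Ramakrishnan's conjectured refinement of strong multiplicity one for GL(3), with the optimal constant 1/18. We assume neither the Ramanujan conjecture nor any local condition.

## 1. Introduction

Let $F$ be a number field with adèle ring $\mathbb A$. Cuspidal representations of $\mathrm{GL}_n(\mathbb A)$ are unitary unless stated otherwise. At an unramified place $v$ of norm $q_v$, let $c_v(\pi)$ be the Satake parameter of $\pi$ and $a_v(\pi)$ its trace. Write $\pi\sim\pi'$ if $\pi'\simeq\pi\otimes\chi$ for a Hecke character $\chi$.

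Wong [Wo] refines two theorems of Ramakrishnan on $\mathrm{GL}_2$.

* If $|a_v(\pi)|=|a_v(\pi')|$ for almost all $v$, then $\pi\sim\pi'$. This gives multiplicity one for $\mathrm{SL}_2$ [R3].
* If $a_v(\pi)=a_v(\pi')$ outside a set of density less than $1/8$, then $\pi\simeq\pi'$ [R1].

We prove the analogues of both for $\mathrm{GL}_3$.

### Previous results

Blasius [Bl] showed that multiplicity one fails for $\mathrm{SL}_n$ when $n\ge3$. Lapid [La] showed that the endoscopic packets of $\mathrm{SL}_3$ have global multiplicity 1 or 2. To our knowledge, no bound was known on the whole cuspidal spectrum.

Gan [Ga] used triality to construct the adjoint lift from $\mathrm{GL}_3$ to $\mathrm{GL}_8$ for representations with a discrete series component at a finite place. He also classified its isobaric decompositions. He raised the problem of determining its fibres and noted the connection with multiplicities for $\mathrm{SL}_3$.

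Ramakrishnan [R2] conjectured that distinct cuspidal representations of $\mathrm{GL}_n$ differ on a set of lower density at least $1/(2n^2)$. This follows from the Ramanujan conjecture but was open for every $n\ge3$. For general $n$, Rajan [Ra] proved that $\sum q_v^{-2/(n^2+1)}$ diverges on the set where they differ. For $n=3$, Walji [Wa] treated essentially self-dual pairs, and obtained the bound $1/28$ when both adjoint lifts exist.

### New results

**Theorem A.** *Let $\pi,\pi'$ be cuspidal representations of $\mathrm{GL}_3(\mathbb A)$ with $|a_v(\pi)|=|a_v(\pi')|$ for almost all $v$. Then $\pi'\sim\pi$ or $\pi'\sim\pi^\vee$.*

Let $\operatorname{Res}\pi$ be the space of restrictions to $\mathrm{SL}_3(\mathbb A)$ of the cusp forms in $\pi$.

**Theorem B.** *Every irreducible representation occurs at most twice in the cuspidal spectrum of $\mathrm{SL}_3(\mathbb A)$. A constituent of $\operatorname{Res}\pi$ occurs exactly once unless $\pi_v^\vee$ is a twist of $\pi_v$ at every place and $\pi^\vee\not\sim\pi$.*

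Blasius's examples attain the bound.

**Theorem C.** *Let $n\in\{2,3\}$, let $\pi\not\simeq\pi'$ be cuspidal representations of $\mathrm{GL}_n(\mathbb A)$, and let $|z|=1$. Then $\{v: a_v(\pi)\ne z\,a_v(\pi')\}$ has lower Dirichlet density at least $1/(2n^2)$.*

The case $n=3$, $z=1$ is Ramakrishnan's conjecture for $\mathrm{GL}_3$. Serre's example attains $1/18$: take a representation with image the Heisenberg group of order 27, and a quadratic twist of it. For $n=2$, the theorem replaces Wong's uniform bound $1/16$ by the optimal $1/8$.

We also need the following statement. Gan sketches an argument for it and defers details to work with Shin and Takanashi, so we include a full proof.

**Theorem D.** *Every cuspidal representation of $\mathrm{GL}_3(\mathbb A)$ has an adjoint lift to $\mathrm{GL}_8(\mathbb A)$.*

### Method and inputs

Following Gan, we view $\mathrm{SL}_3$ as a twisted endoscopic group of $\mathrm{PGSO}_8$. The new step is to apply to the stabilized trace formula a functional that counts generic representations.

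Each twist class on $\mathrm{GL}_3$ with the given adjoint lift contributes 1. The unknown contribution of $G_2$ is nonnegative. In the main case, Arthur's multiplicity formula for $\mathrm{SO}_8$ bounds the total by 2, and $\pi,\pi^\vee$ already account for 2.

Tracking genericity through twisted transfer is in the spirit of Konno [Kn]. Our test functions are of the kind introduced by Labesse [Lb].

The deep inputs are stated in §3. They rest on three recent preprints:

* Halleck-Dubé's proof of the twisted weighted fundamental lemma [HD], which makes the stabilization in [MW] unconditional;
* the paper [A+], which together with [HD] completes [Ar];
* Gan's paper [Ga].

The method does not extend to $n\ge4$.

## 2. Preliminaries

We freely use Rankin–Selberg theory and strong multiplicity one for isobaric representations [JS]. We also use cyclic base change of prime degree, including its fibres, its cuspidality criterion and its compatibility with local parameters [AC, HT].

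A *self-twist* of $\pi$ is a Hecke character $\chi\neq1$ with $\pi\otimes\chi\simeq\pi$. On $\mathrm{GL}_3$ a self-twist is cubic, and $\pi$ is then automorphically induced from the corresponding cyclic cubic field.

Let $\pi$ be cuspidal on $\mathrm{GL}_3$. An *adjoint lift* of $\pi$ is an isobaric representation $\Pi$ of $\mathrm{GL}_8(\mathbb A)$, not assumed unitary, with $c_v(\Pi)=\operatorname{Ad}c_v(\pi)$ for almost all $v$. For such $v$ we have $a_v(\Pi)=|a_v(\pi)|^2-1$.

For a large finite set of places $V$,
$$L^V(s,\pi\times\pi^\vee\otimes\chi)=L^V(s,\chi)\,L^V(s,\pi,\operatorname{Ad}\otimes\chi).\tag{1}$$
Hence the classes $\operatorname{Ad}c_v(\pi)$ determine the self-twists of $\pi$. By unitarity, the eigenvalues of $c_v(\pi)$ have moduli $r_v,1,r_v^{-1}$, where $1\le r_v\le |a_v(\pi)|+2$.

**Lemma 1.** *Let $\Pi$ be an adjoint lift of $\pi$.*

*(a) The cuspidal summands of $\Pi$ are unitary. The characters among them are exactly the self-twists of $\pi$.*

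*(b) $c_v(\Pi)=\operatorname{Ad}c_v(\pi)$ at every finite place where both $\pi$ and $\Pi$ are unramified.*

*Proof.* (a) A nonunitary summand would give $r_v\ge q_v^\epsilon$ for some $\epsilon>0$ and almost all $v$, so $|a_v(\pi)|\to\infty$. This contradicts
$$\sum_{v\notin V} |a_v(\pi)|^2q_v^{-s}\le\log L^V(s,\pi\times\pi^\vee)=\log\tfrac1{s-1}+O(1).$$
For the second assertion, compare the poles at $s=1$ in (1).

(b) Take $V\ni v$. Choose $\chi$ trivial at $v$, and so ramified at the other finite places of $V$ that the twisted local $L$-factors there equal 1. By (1) and the functional equations,
$$\prod_{w\in V}\gamma(s,(1\boxplus\Pi_w)\otimes\chi_w)=\prod_{w\in V}\gamma(s,\pi_w\times\pi_w^\vee\otimes\chi_w).$$
For large $|\operatorname{Im}s|$, only the factors at $v$ have zeros or poles. These factors are periodic, so they have the same divisor.

Let $n(\alpha)$ be the multiplicity of $\alpha$ in $c_v(\Pi)$ minus its multiplicity in $\operatorname{Ad}c_v(\pi)$. Equality of divisors says that $n(\alpha)=n(\alpha/q_v)$. Since $n$ has finite support, $n=0$. ∎

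For isobaric sums $\tau,\tau'$, let $\langle\tau,\tau'\rangle$ be the scalar product of their vectors of cuspidal multiplicities.

**Lemma 2.** *Let each of $\tau,\tau'$ be either cuspidal on some $\mathrm{GL}_n$ with $n\le3$, or an adjoint lift. As $s\to1^+$,*
$$\sum_v a_v(\tau)\overline{a_v(\tau')}\,q_v^{-s}=\langle\tau,\tau'\rangle\log\tfrac1{s-1}+O(1).$$

*Proof.* It suffices to bound the higher prime powers in $\log L^V(s,\tau\times\tau'^\vee)$. Let $R_v$ be the largest modulus of an eigenvalue of $c_v(\tau)$. In each case $R_v\ll1+|a_v(\tau)|$; for an adjoint lift, use $R_v=r_v^2$. By [LRS], $R_v^2\le q_v^{1-\epsilon}$ for some $\epsilon>0$. Thus
$$\sum_v\sum_{k\ge2}(R_v^2/q_v)^k\ll\sum_v(1+|a_v(\tau)|^2)\,q_v^{-1-\epsilon}<\infty .$$
The same holds for $\tau'$, and Cauchy–Schwarz finishes the proof. ∎

Let $j:G_1\to G_0$ be either $\mathrm{SL}_3\to\mathrm{GL}_3$, or $\mathrm{SO}_8\to\mathrm{PGSO}_8$ with $F$ totally complex. The group $Q=G_0(\mathbb A)^1/G_0(F)j(G_1(\mathbb A))$ is compact and abelian. In the second case its characters are the Hecke characters of order at most two.

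**Lemma 3.** *Let $\mathcal V$ be a space of automorphic forms on $G_0(F)\backslash G_0(\mathbb A)^1$, cuspidal in the first case and square-integrable in the second. If $\omega\mathcal V\perp\mathcal V$ for every nontrivial character $\omega$ of $Q$, then $\varphi\mapsto\varphi\circ j$ is a nonzero multiple of an isometry on $\mathcal V$.*

*Proof.* The function $g\mapsto\int_{G_1(F)\backslash G_1(\mathbb A)}|\varphi(j(h)g)|^2dh$ descends to a continuous function on $Q$. Up to a positive constant, its Fourier coefficients are the scalar products of $\omega\varphi$ with $\varphi$. It is therefore constant and proportional to $\|\varphi\|^2$. ∎

## 3. Results used

### 3.1. The triality trace formula

In §§3–5, $F$ is totally complex. Let $G=\mathrm{PGSO}_8$ be split, with a pinning over $\mathbb Z$, torus $T$, Borel subgroup $B$ and Weyl group $W$. Let $\theta$ be a pinned automorphism of order 3.

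The elliptic twisted endoscopic groups of $(G,\theta)$ are the split groups $H=G_2,\ \mathrm{SO}_4,\ \mathrm{SL}_3$. Each datum has trivial outer automorphism group [Ga, §3].

For $H=\mathrm{SL}_3$, the dual embedding is a map $\widetilde{\operatorname{Ad}}:\mathrm{PGL}_3(\mathbb C)\to\mathrm{Spin}_8(\mathbb C)$. Its composite with each of the three 8-dimensional fundamental representations is $\operatorname{Ad}$. The fourth fundamental representation is their common exterior square. Hence, for semisimple $x$, the class of $\operatorname{Ad}x$ determines that of $\widetilde{\operatorname{Ad}}\,x$.

Fix a sufficiently large finite set of places $V$, a family $c=(c_v)_{v\notin V}$ of semisimple classes in $\mathrm{Spin}_8(\mathbb C)$, and a finite set $\Lambda$ of infinitesimal characters of $G$. Let $I_c$ be the part of the discrete twisted trace formula with Satake parameters $c$ and infinitesimal character in $\Lambda$. Let $S^H_c$ be the part of the stable discrete trace formula of $H$ whose Satake parameters map to $c$ and whose infinitesimal character maps into $\Lambda$.

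The stabilization [MW, X.8], [HD] gives, for test functions $f$ on $G(F_V)\theta$,
$$I_c(f)=S_c^{G_2}(f^{G_2})+\tfrac12\,S_c^{\mathrm{SO}_4}(f^{\mathrm{SO}_4})+S_c^{\mathrm{SL}_3}(f^{\mathrm{SL}_3}).\tag{2}$$
The coefficient of $H$ is given by [Ar, (3.2.4)]. It reduces to $|Z(\hat H)|^{-1}$ because all the groups are split and semisimple, the outer automorphism groups are trivial, and $\hat H\cap Z(\hat G)=1$.

We use two structural facts.

* The discrete part of a trace formula is the (twisted) trace on the discrete spectrum, plus terms induced from automorphic representations of proper Levi subgroups.
* The stable discrete part for $H$ is its discrete part, minus multiples of the stable discrete parts of its proper elliptic endoscopic groups.

Let $N:T\to T_\theta=T/(1-\theta)T$ be the quotient map. The torus $T_\theta$ is a split maximal torus of each $H$, and $W_H\subset W^\theta$. The $\theta$-invariant characters of $T(F_v)$ are the $\chi\circ N$, for $\chi$ a character of $T_\theta(F_v)$. Let $\tilde I(\chi)$ be the principal series of $G(F_v)$ induced from $\chi\circ N$, with the natural action of $\theta$ on functions. Let $I^H(\chi)$ be the principal series of $H(F_v)$.

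We normalize transfer factors by the pinning. For these split data this is the Whittaker normalization, and the product over all places is the canonical global factor [KS, §§5.3, 7.3]. Apart from the Weyl discriminants, the factor equals 1 on regular pairs $(Nt,t\theta)$ with $t\in T(F_v)$. Compatibility of transfer with parabolic induction then reads
$$\operatorname{tr}I^H(\chi)(f^H)=\operatorname{tr}\tilde I(\chi)(f).\tag{3}$$

### 3.2. Arthur's classification for $\mathrm{SO}_8$

By [Ar], every automorphic representation of split $\mathrm{SO}_8$ has a weak isobaric lift to $\mathrm{GL}_8$. The lift is not cuspidal if the representation comes from a proper Levi subgroup. By pullback, the same holds for $G$.

**Proposition 4.** *Let $\Pi$ be cuspidal on $\mathrm{GL}_8$, and let $\mathcal A_\Pi$ be the part of the discrete spectrum of $\mathrm{SO}_8$ that lifts to $\Pi$. Fix a global Whittaker datum.*

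*(a) The archimedean components of every summand of $\mathcal A_\Pi$ are irreducible principal series.*

*(b) At most two summands of $\mathcal A_\Pi$, counted with multiplicity, are generic at every place.*

*Proof.* Identify local representations that are conjugate under the outer automorphism, which preserves genericity. By [Ar, Theorem 1.5.2], $\mathcal A_\Pi$ consists of at most two copies of the global packet of $\Pi$. Each local packet is parabolically induced from a twist of a tempered packet of a Levi subgroup.

At a complex place the packet is a single principal series. Its exponents lie in $(-\frac12,\frac12)$, since $\Pi_v$ is generic and unitary. Their pairings with coroots therefore have absolute value less than 1, so it is irreducible [Du].

At a finite place a tempered packet is multiplicity free and has only one generic member [At]. By Rodier's heredity of Whittaker models, the induced packet has at most one generic constituent in total. ∎

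### 3.3. Gan's cuspidality criterion

**Theorem 5** ([Ga, Theorem 1.2]). *Let $\pi$ be cuspidal on $\mathrm{GL}_3$. Suppose that its adjoint lift $\Pi$ is obtained from an automorphic representation of $G$ with Satake parameters $\widetilde{\operatorname{Ad}}\,c_v(\pi)$. Then one of the following holds.*

1. *$\Pi$ has a summand of degree 1 or 2, and $\pi$ is induced from a cubic extension, not necessarily Galois.*
2. *$\Pi$ has type $4+4$, and some quadratic base change of $\pi$ is induced from a cubic extension.*
3. *$\Pi$ has type $3+5$, and $\pi$ is a twist of a self-dual representation.*
4. *$\Pi$ is cuspidal.*

## 4. A functional that counts generic representations

For each place $v$ we define a space $\mathcal E_v$ of test functions on $G(F_v)\theta$, a space $\mathcal D_v$ of linear forms on $\mathcal E_v$, and a linear map $\ell_v:\mathcal D_v\to\mathbb C$.

The *normalized value* of a twisted character $\Theta$ at a regular element $t\theta$, with $t\in T(F_v)$, is
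$$|\det(1-\operatorname{Ad}(t\theta)\mid\mathfrak g/\mathfrak t)|^{1/2}\,\Theta(t\theta).$$
It depends only on $Nt$. For $\tilde I(\chi)$ it equals $\sum_{w\in W^\theta}(w\chi)(Nt)$.

### Complex places

Let $\mathcal E_v$ consist of all $K_v$-finite test functions, and let $\mathcal D_v$ be spanned by the forms $\operatorname{tr}\tilde I(\chi)$. Put
$$\ell_v\Big(\sum_\chi m_\chi\operatorname{tr}\tilde I(\chi)\Big)=\sum_\chi m_\chi .$$
This is well defined, since it is $|W^\theta|^{-1}$ times the limit of the normalized value as $Nt\to1$.

### Finite places

Identify $X_*(T_\theta)\otimes\mathbb R$ with its dual by an invariant scalar product. Let $\mathcal C$ be the open chamber of $W^\theta$ determined by $B$. Choose the Borel subgroup of $H$ so that its chamber $\mathcal C_H$ contains $\mathcal C$, and put
$$Y_H=\{y\in W^\theta:y\mathcal C\subset\mathcal C_H\}.$$
Fix a uniformizer $\varpi$. For unramified $\chi$, define its real part $\nu(\chi)$ by $|\chi(\lambda(\varpi))|=q_v^{-\langle\nu(\chi),\lambda\rangle}$.

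Let $\lambda\in X_*(T_\theta)\cap\mathcal C$. The elements $t\theta$ with $Nt\in\lambda(\varpi)T_\theta(\mathcal O_v)$ are strongly regular, and their conjugates form an open set. Choose a test function $e_\lambda$ supported on this set, with constant normalized orbital integrals there. By the Weyl integration formula, we may scale it so that $\Theta(e_\lambda)$ is the average normalized value of $\Theta$ on $\lambda(\varpi)T_\theta(\mathcal O_v)$. Let $\mathcal E_v$ be the span of the $e_\lambda$.

Define $e_{H,\mu}$ on $H(F_v)$ in the same way, for $\mu\in X_*(T_\theta)\cap\mathcal C_H$. Since the transfer factor is constant on the split torus,
$$e_\lambda^H=\sum_{y\in Y_H}e_{H,y\lambda}$$
is a scalar multiple of a transfer of $e_\lambda$. The scalar is 1: for unramified $\chi$, both sides of (3) evaluate to $\sum_{w\in W^\theta}(w\chi)(\lambda(\varpi))$. We always use this transfer.

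Let $\mathcal D_v$ consist of the forms
$$e_\lambda\longmapsto\sum_{\chi\ \mathrm{unramified}}m(\chi)\,\chi(\lambda(\varpi))\qquad\text{(finite sum)}.\tag{4}$$
The coefficients are unique, by linear independence of characters of the semigroup $X_*(T_\theta)\cap\mathcal C$. Define the value of $\ell_v$ on (4) to be
$$\sum_{\nu(\chi)\in\overline{\mathcal C}}\frac{m(\chi)}{|W^\theta_{\nu(\chi)}|},$$
where the subscript denotes the stabilizer. Exactly $|W^\theta_{\nu}|$ elements of $W^\theta$ move a given $\nu$ into $\overline{\mathcal C}$. Hence $\ell_v(\operatorname{tr}\tilde I(\chi))=1$ for unramified $\chi$.

By Casselman's character formula in its twisted form [Ro], every twisted character has the form (4) on $\mathcal E_v$. The coefficient $m(\chi)$ is the trace of $\theta$ on the generalized $\chi\circ N$-eigenspace of the normalized Jacquet module along $B$.

Similarly, if $\sigma$ is a finite length representation of $H(F_v)$, then
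$$\operatorname{tr}\sigma(e^H_\lambda)=\sum_{y\in Y_H}\ \sum_{\chi\ \mathrm{unramified}}m_\sigma(\chi)\,(y^{-1}\chi)(\lambda(\varpi)),\tag{5}$$
where $m_\sigma(\chi)\ge0$ is the multiplicity of $\chi$ in its normalized Jacquet module. In particular, representations with no Iwahori-fixed vector contribute zero on either side.

### Properties

We recall a standard fact. By an *exponent* we mean a character occurring in the normalized Jacquet module along a Borel subgroup.

**Lemma 6.** *For a split $p$-adic group with connected centre, an irreducible representation having an unramified exponent $\chi$ with dominant real part is the generic constituent of the principal series $I(\chi)$. This constituent occurs once in $I(\chi)$.*

*Proof.* The Aubert dual has the exponent $w_0\chi$, where $w_0$ is the longest Weyl element. So it embeds in $I(w_0\chi)$.

The Levi subgroups have connected centre, so their unitary unramified principal series are irreducible [Ka]. By the Langlands classification, $I(w_0\chi)$ therefore has a unique irreducible subrepresentation. It is spherical by the Gindikin–Karpelevich formula.

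The Aubert dual of the spherical constituent is the generic one [BM]. It occurs once because $I(\chi)$ has a unique Whittaker functional up to scalars. ∎

For a representation $\sigma$ of $H(F_v)$, write $\ell_v(\sigma)$ for the value of $\ell_v$ on the form $f\mapsto\operatorname{tr}\sigma(f^H)$.

**Lemma 7.**

*(a) If $\sigma$ is irreducible, this form lies in $\mathcal D_v$, and $\ell_v(\sigma)\ge0$.*

*(b) Let $\pi_v$ be a generic irreducible representation of $\mathrm{GL}_3(F_v)$, with an Iwahori-fixed vector if $v$ is finite. Then $\ell_v(\pi_v|_{\mathrm{SL}_3})=1$.*

*(c) Let $P$ be a $\theta$-stable irreducible representation of $G(F_v)$, extended to $G(F_v)\rtimes\langle\theta\rangle$. If $v$ is complex, assume that $P$ is a principal series. Then its twisted character $\Theta_P$ lies in $\mathcal D_v$ and $|\ell_v(\Theta_P)|\le1$. Moreover $\ell_v(\Theta_P)=0$ unless $P$ is generic.*

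*Proof for finite $v$.* If $\nu\in\overline{\mathcal C}_H$, the number of $y\in Y_H$ with $y^{-1}\nu\in\overline{\mathcal C}$ is $|W^\theta_\nu|/|W_{H,\nu}|$. Otherwise it is zero. So (5) gives
$$\ell_v(\sigma)=\sum_{\nu(\chi)\in\overline{\mathcal C}_H}\frac{m_\sigma(\chi)}{|W_{H,\nu(\chi)}|}\ \ge\ 0,$$
which proves (a).

This expression equals 1 on a full unramified principal series. By Lemma 6 for $\mathrm{GL}_3$, the whole contribution comes from the generic constituent. This proves (b).

For (c), suppose $\ell_v(\Theta_P)\ne0$. Then $P$ has an unramified exponent $\chi\circ N$ with dominant real part. By Lemma 6, $P$ is the generic constituent of $\tilde I(\chi)$, and no other constituent contributes to $\ell_v(\operatorname{tr}\tilde I(\chi))=1$. Two extensions of $P$ differ by a cube root of unity, so $|\ell_v(\Theta_P)|=1$.

*Proof for complex $v$.* Principal series span the Grothendieck group of $H(\mathbb C)$ [Du], and each has exactly one generic constituent [Ko]. By (3), $\ell_v(\sigma)$ is therefore 1 if $\sigma$ is generic and 0 otherwise. This proves (a) and (b).

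For (c), write $P=I(\mu)$. It is generic, and $\theta\mu\in W\mu$. A character of $T(\mathbb C)$ is given by three vectors in $X^*(T)\otimes\mathbb R$: its discrete parameter, and the real and imaginary parts of its continuous parameter.

Each $W$-orbit contains a unique triple whose pairing with every positive coroot is lexicographically nonnegative. Since $\theta$ preserves this condition, we may take $\theta\mu=\mu$, say $\mu=\chi\circ N$. Then $\Theta_P$ is a cube root of unity times $\operatorname{tr}\tilde I(\chi)$. ∎

## 5. The count

Call a cuspidal representation of $\mathrm{GL}_3(\mathbb A)$ *semistable* if $F$ is totally complex and every finite component has a nonzero Iwahori-fixed vector.

**Proposition 8.** *Let $\pi$ be semistable with no self-twist.*

*(a) There is an automorphic representation of $G$ with Satake parameters $\widetilde{\operatorname{Ad}}\,c_v(\pi)$ for almost all $v$. Hence $\pi$ has an adjoint lift $\Pi$.*

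*(b) Suppose that $\Pi$ is cuspidal and has no quadratic self-twist. Then the semistable representations with adjoint lift $\Pi$ lie in at most two twist classes.*

*Proof.* Let $\pi=\pi_1,\dots,\pi_k$ be semistable, pairwise inequivalent under twisting, and with the same classes $\operatorname{Ad}c_v(\pi_i)$ for almost all $v$. By (1), none has a self-twist. For (a) we take $k=1$.

Choose $V$ so large that these classes agree outside $V$. In case (b), require also that they equal $c_v(\Pi)$ there. Put $c_v=\widetilde{\operatorname{Ad}}\,c_v(\pi_i)$, which is independent of $i$ by §3.1. Let $\Lambda$ contain the images of the infinitesimal characters of all the $\pi_i$.

**Step 1: the degenerate terms vanish.** Consider $\mathrm{SO}_4$, and all groups reached from the three groups $H$ by passing, one or more times, to a proper Levi subgroup or a proper elliptic endoscopic group. Suppose that $c$ comes from an automorphic representation of one of these groups. Then $\pi$ has an adjoint lift with a character as a summand:

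* For $\mathrm{SO}_4$, the lift is $1\boxplus\operatorname{Ad}\tau_1\boxplus(\tau_1\boxtimes\tau_2)$ with $\tau_1,\tau_2$ on $\mathrm{GL}_2$. It is automorphic by [GJ, R3].
* For $\mathrm{PGL}_3$, which is endoscopic for $G_2$, it is $1\boxplus1\boxplus\tau\boxplus\tau^\vee$.
* For a Levi subgroup $\mathrm{GL}_2$, it is a sum of twists of symmetric powers of degree at most 2, and it contains 1.
* For a torus, the splitting field is cyclic of degree at most 3. The lift is then a sum of characters and of inductions of characters from that field. The zero weight space contributes characters.

Each possibility contradicts Lemma 1(a). Thus $S_c^{\mathrm{SO}_4}=0$, and for the other two groups $S^H_c$ is a trace on the discrete spectrum. Formula (2) becomes
$$I_c(f)=\sum_{H=G_2,\ \mathrm{SL}_3}\ \sum_\sigma m(\sigma)\operatorname{tr}\sigma_V(f^H).\tag{6}$$
Here $\sigma$ runs over the discrete automorphic representations of $H$ that are unramified outside $V$ and lie over $c$ and $\Lambda$, and $m(\sigma)\ge0$ is the multiplicity.

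**Step 2: the lower bound.** Restrict (6) to $\bigotimes_{v\in V}\mathcal E_v$. Only representations with Iwahori-fixed vectors at the finite places of $V$ contribute. By Harish-Chandra's finiteness theorem, there are finitely many.

By Lemma 7(a), the restriction of $I_c$ lies in $\bigotimes_{v\in V}\mathcal D_v$. So we may apply $\ell=\bigotimes_{v\in V}\ell_v$, and every term on the right becomes nonnegative.

By Lemma 3, $\bigoplus_i\pi_i|_{\mathrm{SL}_3(\mathbb A)}$ embeds in the cuspidal spectrum of $\mathrm{SL}_3$. The local components of $\pi_i$ are generic, so each $\pi_i$ contributes 1 by Lemma 7(b). Therefore
$$\ell(I_c)\ge k.\tag{7}$$
In particular $I_c\ne0$. Together with §3.2, this proves (a).

**Step 3: the upper bound.** Assume the hypotheses of (b). Since $\Pi$ is cuspidal, no proper Levi subgroup of $G$ contributes to $I_c$. So $I_c$ is the twisted trace on the part $\mathcal V$ of the discrete spectrum of $G$ belonging to $c$ and $\Lambda$.

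Let $\omega$ be a nontrivial quadratic Hecke character. Twisting by $\omega$ multiplies the half-spin images of Satake parameters by $\omega$. Those images are the classes $c_v(\Pi)$, and $\Pi\otimes\omega\not\simeq\Pi$. Hence $\omega\mathcal V\perp\mathcal V$, and by Lemma 3, restriction to $\mathrm{SO}_8$ embeds $\mathcal V$ in $\mathcal A_\Pi$.

Let $P$ be an irreducible summand of $\mathcal V$, of multiplicity $m(P)$. At an archimedean place, $P_v$ is an irreducible principal series, by Proposition 4(a) and the surjectivity of $\mathrm{SO}_8(\mathbb C)\to G(\mathbb C)$.

For $v\notin V$, the eigenvalues of $c_v(\Pi)$ have modulus less than $q_v^{1/2}$. So no root takes the value $q_v$ on $c_v$. Hence $P_v$ is an irreducible principal series [Ka], and in particular is generic.

If $P_v$ is also generic at every finite $v\in V$, then $P|_{\mathrm{SO}_8(\mathbb A)}$ has a summand that is generic everywhere for our Whittaker datum. Proposition 4(b) gives
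$$\sum_{P:\ P_V\ \mathrm{generic}}m(P)\le2.$$

Finally, $I_c=\sum_P\epsilon(P)\,\Theta_{P_V}$, summed over the $\theta$-stable $P$. Here $\epsilon(P)$ is the trace of an operator of order dividing 3 on the multiplicity space, so $|\epsilon(P)|\le m(P)$. Lemma 7(c) now gives $|\ell(I_c)|\le2$. With (7), this shows that $k\le2$. ∎

## 6. Proofs of Theorems D, A and B

Now let $F$ be any number field. By a *tower* we mean a finite succession of cyclic extensions of prime degree.

Given finitely many cuspidal representations of $\mathrm{GL}_3$, let $\Sigma$ consist of the real places and the finite places where one of them ramifies. For $v\in\Sigma$, choose a finite Galois extension $L_v/F_v$ that is $\mathbb C$ if $v$ is real, and that kills inertia in the local parameters if $v$ is finite.

Local Galois groups are solvable. So there are primes $p_1,\dots,p_r$ and chains
$$F_v=L_{v,0}\subset L_{v,1}\subset\dots\subset L_{v,r}=L_v\qquad(v\in\Sigma)$$
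whose $i$-th steps are trivial or cyclic of degree $p_i$. Call the least possible $r$ the *height*. Height zero means semistable.

If $r>0$, the Grunwald–Wang theorem gives infinitely many cyclic extensions $E/F$ of degree $p_1$ with completions $L_{v,1}$ above $\Sigma$. We may also require any finite set of places outside $\Sigma$ to split. Base change to such an $E$ lowers the height.

### Proof of Theorem D

If $\pi$ has a self-twist $\eta$, write $\pi=\mathrm{AI}_{K/F}(\mu)$, and let $\gamma$ generate $\operatorname{Gal}(K/F)$. Then
$$\eta\boxplus\eta^2\boxplus\mathrm{AI}(\mu^\gamma/\mu)\boxplus\mathrm{AI}(\mu/\mu^\gamma)\tag{8}$$
is an adjoint lift.

Otherwise we use induction on the height. Height zero is Proposition 8(a).

For positive height, enumerate the finite places outside $\Sigma$ as $v_1,v_2,\dots$. Choose distinct extensions $E_j$ as above, with $v_1,\dots,v_j$ split in $E_j$. Each $\pi_{E_j}$ is cuspidal and has an adjoint lift $\Pi_j$, by (8) or by induction. By strong multiplicity one, $\Pi_i$ and $\Pi_j$ have the same base change to $E_iE_j$.

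Ramakrishnan's descent criterion [Ki, Appendix 1] applies to any such compatible infinite family of isobaric representations over cyclic extensions of a fixed prime degree. It gives an isobaric $\Pi$ over $F$ with $\Pi_{E_j}\simeq\Pi_j$ for all large $j$.

Let $v\notin\Sigma$ be a finite place where $\Pi$ is unramified. For large $j$ it splits in $E_j$, and Lemma 1(b) over $E_j$ gives $c_v(\Pi)=\operatorname{Ad}c_v(\pi)$. ∎

### Proof of Theorem A

The adjoint lifts $\Pi,\Pi'$ satisfy $a_v(\Pi)=a_v(\Pi')$ for almost all $v$. Lemma 2 gives $\langle\Pi,\Pi\rangle-2\langle\Pi,\Pi'\rangle+\langle\Pi',\Pi'\rangle=0$, so $\Pi\simeq\Pi'$. In particular, $\pi$ and $\pi'$ have the same self-twists.

**(i) Representations with a self-twist.** Write $\pi=\mathrm{AI}_{K/F}(\mu)$ and $\pi'=\mathrm{AI}_{K/F}(\mu')$ with the same $K$. Base changing (8) to $K$ shows that
$$\mu'^\gamma/\mu'=(\mu_1^\gamma/\mu_1)^{\pm1}$$
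for some conjugate $\mu_1$ of $\mu$. So $\mu'\mu_1^{\mp1}$ is Galois invariant, and hence equals $\chi\circ N_{K/F}$ for some $\chi$. Thus $\pi'$ is $\pi\otimes\chi$ or $\pi^\vee\otimes\chi$.

**(ii) Descent.** Suppose that $\pi$ has no self-twist, that $E/F$ is cyclic of prime degree $p$, and that $\pi'_E\simeq\pi_E\otimes\chi$. We claim that $\pi'\sim\pi$.

Let $X$ be the group of Hecke characters of $E$ fixing $\pi_E$. It is a finite 3-group, and $\gamma\mapsto\chi^\gamma/\chi$ is a cocycle of $\operatorname{Gal}(E/F)$ with values in $X$. If $p\ne3$, it is a coboundary.

If $p=3$, then $X=1$. Otherwise $X$ would have a nontrivial Galois-fixed element $\xi\circ N_{E/F}$. Then $\pi\otimes\xi\simeq\pi\otimes\eta$ with $\eta\circ N_{E/F}=1$, and $\xi\eta^{-1}$ would be a self-twist of $\pi$.

In both cases we may take $\chi$ to be Galois invariant, so $\chi=\chi_0\circ N_{E/F}$. Then $\pi'$ and $\pi\otimes\chi_0$ have the same base change, which proves the claim. The same argument applies with $\pi^\vee$ in place of $\pi$.

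**(iii) Reduction.** If $\pi$ acquires a self-twist in some tower, apply (i) at the first such stage and descend by (ii). So assume that this never happens. By (ii), we may pass up a tower and assume that $\pi$ and $\pi'$ are semistable.

By Proposition 8(a), Theorem 5 applies to $\pi$, to $\pi'$, and to their quadratic base changes. Cases 1 and 2 cannot occur, because a representation induced from a cubic extension has a self-twist over an extension of degree at most two.

If $\Pi$ is cuspidal, it has no quadratic self-twist. Otherwise one of its quadratic base changes would have type $4+4$.

**(iv) The remaining cases.** Suppose that $\pi^\vee\simeq\pi\otimes\chi$. Comparing central characters shows that $\chi$ is a square. So $\pi$ is a twist of a self-dual $\tau$, which we may take to have trivial central character. By [R4], $\tau=\operatorname{Ad}\tau_0$ for some $\tau_0$ on $\mathrm{GL}_2$. By [Ki],
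$$\Pi=\tau\boxplus\big(\operatorname{Sym}^4\tau_0\otimes\omega_{\tau_0}^{-2}\big).\tag{9}$$

If $\Pi$ has type $3+5$, then Theorem 5 and (9) show that $\pi$ and $\pi'$ are both twists of its unique summand of degree 3. So $\pi\sim\pi'$.

If $\Pi$ is cuspidal, then (9) shows that $\pi\not\sim\pi^\vee$. By Proposition 8(b), the representations $\pi,\pi^\vee,\pi'$ lie in at most two twist classes. Hence $\pi'\sim\pi$ or $\pi'\sim\pi^\vee$. ∎

### Proof of Theorem B

We use the following standard facts [HS, Chapters 2 and 4].

* The cuspidal spectrum of $\mathrm{SL}_3$ is the sum of the spaces $\operatorname{Res}\pi$, each of which depends only on the twist class of $\pi$.
* Each $\operatorname{Res}\pi$ is a quotient of the multiplicity-free representation $\pi|_{\mathrm{SL}_3(\mathbb A)}$.
* Two irreducible representations of $\mathrm{GL}_3(F_v)$ whose restrictions to $\mathrm{SL}_3(F_v)$ share a constituent are twists of each other.

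Suppose that $\sigma$ occurs in both $\operatorname{Res}\pi$ and $\operatorname{Res}\pi'$. Then $\pi'_v$ is a twist of $\pi_v$ at every place. By Theorem A, $\operatorname{Res}\pi'$ equals $\operatorname{Res}\pi$ or $\operatorname{Res}\pi^\vee$.

So the $\sigma$-isotypic space lies in $\operatorname{Res}\pi+\operatorname{Res}\pi^\vee$, and the multiplicity is at most two. If it equals two, these two spaces are distinct and both contain $\sigma$. This gives the stated condition. ∎

## 7. Proof of Theorem C

For sequences indexed by the places unramified for $\pi$ and $\pi'$, put
$$(x,y)_s=\frac{\sum_vx_v\overline{y_v}\,q_v^{-s}}{\log\frac1{s-1}},\qquad\|x\|_s^2=(x,x)_s .$$
Let $a_v=a_v(\pi)$ and $d_v=a_v-z\,a_v(\pi')$. Let $S$ be the support of $d$, and put $\delta_s=\|1_S\|_s^2$. We must show that $\liminf_{s\to1^+}\delta_s\ge1/(2n^2)$.

By Lemma 2, $(a,d)_s\to1$ and $\|d\|^2_s\to2$. Since $(a,d)_s=(a1_S,d)_s$, Cauchy–Schwarz gives
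$$\liminf_{s\to1^+}\|a1_S\|_s^2\ge\tfrac12.\tag{10}$$
From here on only $\pi$ matters, so we avoid the mixed fourth moments used in [Wa, Wo].

If $\pi_v$ is tempered for almost all $v$, then $\|a1_S\|_s^2\le n^2\delta_s+o(1)$, and (10) proves the theorem.

Otherwise we use a fourth moment, as in [R1, Wa]. Let $\Pi$ be the adjoint lift of $\pi$, which for $n=2$ is that of [GJ]. We have $|a_v|^2=1+a_v(\Pi)$ and $\langle1,\Pi\rangle=0$. Lemma 2 gives
$$\big\||a|^2\big\|^2_s\longrightarrow M:=1+\langle\Pi,\Pi\rangle .$$
By Cauchy–Schwarz, $\|a1_S\|_s^4\le(M+o(1))\,\delta_s$. Hence (10) gives $\liminf\delta_s\ge1/(4M)$.

If $n=2$, then $\pi$ is not dihedral, since dihedral representations are tempered. So $\Pi$ is cuspidal, $M=2$, and the bound is $1/8$.

If $n=3$, then $\pi$ acquires no self-twist in any tower. Otherwise a base change of $\pi$ would be induced from a unitary character, and $\pi$ would be tempered at almost all places. Pass to a tower over which $\pi$ is semistable. As in step (iii) above, the base change of $\Pi$ is cuspidal or has type $3+5$.

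It follows that $\Pi$ has at most two cuspidal summands, and that they are distinct. Thus $M\le3$, and $\liminf\delta_s\ge1/12>1/18$. ∎
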